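\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\begin{document}

\title[Equivalence relations with property T]{Every measure preserving equivalence relation is contained in one with property T}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cR$ be a countable measure preserving equivalence relation on a nonatomic standard probability space $(X,\mu)$. We prove that $\cR$ is contained in an ergodic equivalence relation on the same space which has property T. This settles a problem of Chifan, Drimbe and Ioana. In fact, every countable subgroup of $\Aut(X,\mu)$ lies in a Kazhdan subgroup generated by two finite groups of bounded order. The same holds for the outer automorphism group of the hyperfinite II$_1$ factor, which gives irreducible subfactors with property T standard invariant.
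\end{abstract}

\maketitle

\section{Introduction}

A countable probability measure preserving (p.m.p.) equivalence relation $\cR$ on $(X,\mu)$ can be enlarged by adjoining further transformations of $X$. One may ask whether this can be done so that the result has property T in the sense of Zimmer [Zi]. The analogous questions for groups and for von Neumann algebras have positive answers. Every countable group embeds into a Kazhdan group ([De], [Ol]), and every separable tracial von Neumann algebra embeds into a II$_1$ factor with property T [CDI, theorem A].

For equivalence relations the problem is stated as open in the introduction of [CDI]. The best result we know of is proved there: if $\Delta_Y$ is the trivial relation on a nonatomic space $Y$, then $\cR\times\Delta_Y$ is contained in an ergodic property T relation on $X\times Y$. The proof uses the wreath-like products of [CIOS], and the extra space $Y$ carries infinitely many commuting copies of $\cR$. Since $\cR\times\Delta_Y$ is not ergodic, that result does not apply to any ergodic relation. We show in this note that no extra space is needed. Every countable group of measure preserving transformations of $X$ is contained in a Kazhdan group of transformations of $X$ itself.

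Our construction has some resemblance to that of Bisch and Popa [BP]. They treat a subfactor as a composition of two simple inclusions and pass to a locally trivial inclusion, in which automorphisms are placed side by side along a diagonal. Property T is then read off from a group generated by two finite groups acting on one algebra. Our proof has three steps. First, an arbitrary transformation of $X=X_1\times X_2\times X_3$ is shown to be a composition of transformations which are trivial on $X_1$ or on $X_3$. Next, countably many such pieces are placed side by side in one diagonal transformation $x$ of finite order. Finally, $x$ is made part of a Kazhdan group generated by two finite groups. The argument also applies to the hyperfinite II$_1$ factor $R$, where it leads back to the subfactors of [BH] and [BP].

Several ideas are borrowed. The first step is a measurable counterpart of a lemma of Dixon, Neumann and Thomas on infinite symmetric groups [DNT]. Coding countably many elements in one infinite product goes back to [NN] and [Gal]. Our criterion for property T is a variant of the angle criteria of [DJ], [EJ] and [Ka2], which were applied to groups of polynomial transformations in [CK].

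The paper has two sections. Section 1 contains the notions of property T that we use and the results we quote. In section 2 we state the main theorem and prove the decomposition results, propositions 2.2 and 2.3. The Kazhdan group is constructed in theorem 2.6, from which the main theorem is deduced. We close with the application to subfactors and some questions.

\section{Property T}

If a group $G$ acts unitarily on a Hilbert space $\cH$, we write $\cH^G$ for the space of invariant vectors, and $\cH^g$ if $G$ is generated by $g$. A countable group $G$ has \emph{Kazhdan's property T} if $\cH^G\neq0$ whenever $\cH$ has almost invariant unit vectors. In this case, for every generating set $\Sigma$ of $G$ there is a constant $D$ such that
\begin{equation}\label{kaz}
\dist(\xi,\cH^G)\le D\,\sup_{g\in\Sigma}\|g\xi-\xi\|
\end{equation}
for all representations $\cH$ and all $\xi\in\cH$. The same constant works for all quotients of $G$. A normal subgroup $N\subset G$ has \emph{relative property T} if unit vectors that are sufficiently invariant under a suitable finite subset of $G$ are as close to $\cH^N$ as we wish, uniformly in $\cH$. See [BHV] for these facts.

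\begin{definition}[{[CJ]}]
A II$_1$ factor $M$ has \emph{property T} if there are a finite set $F\subset M$ and $\delta>0$ with the following property. Every $M$-$M$ bimodule that contains a unit vector $\xi$ with $\|a\xi-\xi a\|<\delta$ for all $a\in F$ contains a nonzero $M$-central vector.
\end{definition}

Let $\cS$ be an ergodic p.m.p. equivalence relation on $X$, with von Neumann algebra $L(\cS)$ [FM]. Zimmer's property T for $\cS$ is equivalent to the above condition for $M=L(\cS)$, restricted to vectors $\xi$ that commute with $L^\infty(X)$. This is the relative property T of [BP, definition 1.1]; see [CDI, section 2.3]. In particular, $\cS$ has property T whenever $L(\cS)$ does.

For a unital ring $A$, let $EL_n(A)$ be the group generated by the elementary matrices $e_{kl}(a)$, where $k\ne l$ and $a\in A$.

\begin{theorem}
Let $A$ be a finitely generated unital associative ring.
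\begin{enumerate}
\item[i)] $EL_3(A)$ has property T \textup{[EJ, theorem 1.1]}.
\item[ii)] $A^2$ has relative property T in $A^2\rtimes EL_2(A)$ \textup{[Ka1]}.
\end{enumerate}
\end{theorem}

\begin{theorem}[{[BH], [BP, theorem 2.1]}]
Let $H$ and $K$ be finite groups with outer actions on a II$_1$ factor $M$. The subfactor $M^H\subset M\rtimes K$ is irreducible if and only if $H\cap K$ is trivial in $\Out(M)$. Its standard invariant has property T if and only if the subgroup of $\Out(M)$ generated by $H$ and $K$ has Kazhdan's property T.
\end{theorem}

From now on $(X,\mu)$ is a nonatomic standard probability space and $R$ is the hyperfinite II$_1$ factor.

\begin{theorem}[{[Fa], [Co]}]
The groups $\Aut(X,\mu)$ and $\Out(R)$ are simple.
\end{theorem}

Consequently, for every prime $p$, the group $\Aut(X,\mu)$ is generated by its elements of order $p$. The same is true for $\Aut(R)$ modulo inner automorphisms. We also need a standard category argument.

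\begin{lemma}
Let $\Phi$ be a continuous map from a nonempty Polish space $P$ to a Polish group. Suppose that $\Phi(U)$ is somewhere dense for every nonempty open $U\subset P$. Then $\Phi(P)$ generates an open subgroup.
\end{lemma}

\begin{proof}
If $\Phi(P)$ were covered by countably many closed nowhere dense sets, the preimage of one of them would contain a nonempty open set, contrary to the hypothesis. So $\Phi(P)$ is nonmeager. It is analytic and therefore has the Baire property. By Pettis' theorem [Ke, 9.9], $\Phi(P)^{-1}\Phi(P)$ is a neighborhood of the identity.
\end{proof}

\section{Equivalence relations with property T}

The goal of this section is the following theorem.

\begin{theorem}
Every countable p.m.p. equivalence relation $\cR$ on $(X,\mu)$ is contained in an ergodic countable p.m.p. equivalence relation $\cS$ on $(X,\mu)$ with property T. One can choose $\cS$ so that it has cost $1$ and the II$_1$ factor $L(\cS)$ has property T.
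\end{theorem}

We will deduce it from a statement about groups, theorem 2.6 below. Let us first fix coordinates. Let $J$ be a countably infinite set, and put $I_k=J\times\{k\}$ and $I=I_1\cup I_2\cup I_3$. We take $X=\F_2^I$ with Haar measure, and
\[
R=L^\infty(X)\rtimes\F_2^{(I)}=\bigotimes_{i\in I}M_2(\mathbb C),
\]
where $\F_2^{(I)}$ is the subgroup of finitely supported vectors. For $\Omega\subset I$, let $R_\Omega$ be the tensor product over $\Omega$.

The letter $\G$ stands for either of the Polish groups $\Aut(X,\mu)$ and $\Aut(R)$. Let $\G_\Omega$ be the closed subgroup of elements $g\times\mathrm{id}$, resp. $g\otimes\mathrm{id}$, where $g$ acts on the coordinates in $\Omega$. Subgroups belonging to disjoint sets commute, and infinite products over pairwise disjoint sets are well defined. An element is \emph{finitary} if it lies in $\G_F$ for a finite set $F$. The finitary elements of $\G_\Omega$ are dense in $\G_\Omega$. Permutations of $I$ act by permuting coordinates, and we regard them as elements of $\G$. We abbreviate
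\[
\G_{12}=\G_{I_1\cup I_2},\qquad \G_{23}=\G_{I_2\cup I_3}.
\]

\begin{proposition}
$\G=\Aut(X,\mu)$ is generated, as an abstract group, by $\G_{12}$ and $\G_{23}$.
\end{proposition}

\begin{proof}
Let $h\in\G_F$ with $F$ finite. Let $w_1\in\G_{12}$ and $w_3\in\G_{23}$ exchange $F\cap I_1$ and $F\cap I_3$, respectively, with two disjoint subsets of $I_2\setminus F$. Then
\begin{equation}\label{five}
h=w_1\,w_3\,h^\flat\,w_3\,w_1,\qquad\text{where } h^\flat=w_3w_1hw_1w_3\in\G_{I_2}.
\end{equation}
So $\G_{12}$ and $\G_{23}$ generate a dense subgroup, and it suffices to show that this subgroup is open. We apply lemma 1.5 to the multiplication map
\[
\Phi:(\G_{12}\times\G_{23}\times\G_{12}\times\G_{23}\times\G_{12})^3\to\G .
\]

The topology of $\G$ is given by the pseudometrics
\[
d_F(g,h)=\mu\{\omega:(g\omega)|_F\ne(h\omega)|_F\},\qquad F\subset I\text{ finite}.
\]
We say that $g$ \emph{induces} $h\in\G_F$ on $F$ if $d_F(g,h)=0$. This relation is compatible with products.

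Let $U=U_1\times\dots\times U_{15}$ be a nonempty open box. Choose finitary elements $u_j\in U_j$. Choose a finite set $F_0$ and $\varepsilon>0$ such that all $u_j$ lie in $\G_{F_0}$, and such that $U_j$ contains every element $g$ of the $j$-th factor with $d_{F_0}(g,u_j)\le\varepsilon$. Choose a finite set $Z\subset I_2\setminus F_0$ so large that $E=\{\omega:\omega|_Z=0\}$ has measure at most $\varepsilon$. For a finite set $F\supset F_0\cup Z$, put
\begin{align*}
P_F&=\{h\in\G_F:(h\omega)|_{F_0}=\omega|_{F_0}\text{ for all }\omega\},\\
Q_F&=\{h\in\G_F:h\omega=\omega\text{ for all }\omega\notin E\}.
\end{align*}
Both groups are normalized by $\G_{F_0}$.

\smallskip
\emph{Step 1. For every $h\in P_F\cup Q_F$ there are $g_j\in U_j$, $1\le j\le5$, such that $g_1\cdots g_5$ induces $u_1\cdots u_5h$ on $F$.}

Suppose first that $h\in Q_F$. Write $u_1\cdots u_5h$ as a product of five elements as in \eqref{five}. These five elements and the $u_j$ all leave $E$ invariant, and $E$ depends only on coordinates in $I_2$. Let $g_j$ be equal to the $j$-th of the five elements on $E$, and to $u_j$ outside $E$. Then $g_j$ belongs to the $j$-th factor and $d_{F_0}(g_j,u_j)\le\mu(E)\le\varepsilon$. Moreover $g_1\cdots g_5=u_1\cdots u_5h$.

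Suppose now that $h\in P_F$. Put $h'=(u_4u_5)h(u_4u_5)^{-1}\in P_F$ and $W=F\setminus F_0$. Write
\[
\alpha=\omega|_{F_0\setminus I_3},\qquad\beta=\omega|_{F_0\cap I_3}.
\]
Then $h'$ acts on $\omega|_W$ by a permutation $h'_{\alpha,\beta}$ of $\F_2^W$. We define three transformations.
\begin{itemize}
\item Let $w\in\G_{12}$ exchange $W\cap I_1$ with a subset of $I_2\setminus F$. It carries $W$ to a set $W'\subset I_2\cup I_3$.
\item For every possible value $\gamma$ of $\beta$, choose a copy $W_\gamma\subset I_2$ of $W$. We take these copies disjoint from each other and from $F\cup W'$. Let $v\in\G_{23}$ read $\beta$ and exchange the coordinates in $W'$ with those in $W_\beta$.
\item Let $f\in\G_{12}$ read $\alpha$ and apply $h'_{\alpha,\gamma}$ to the coordinates in $W_\gamma$, for all $\gamma$ simultaneously.
\end{itemize}
The product $wvfvw$ carries $\omega|_W$ to $W_\beta$, applies $h'_{\alpha,\beta}$ there, and carries the result back. So it induces $h'$ on $F$. Now $w$ commutes with all $u_j$, and $v$ commutes with $u_3\in\G_{F_0\setminus I_3}$. Therefore
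\[
(u_1w)(u_2v)(u_3f)(vu_4)(wu_5)=u_1u_2u_3\,(wvfvw)\,u_4u_5 .
\]
The right hand side induces $u_1\cdots u_5h$ on $F$. Let $g_1,\dots,g_5$ be the five factors on the left. Since $w$, $v$ and $f$ do not change $\omega|_{F_0}$, we have $d_{F_0}(g_j,u_j)=0$, so $g_j\in U_j$. This proves step 1.

The same argument applies to the other two groups of five factors. Put $u=u_1\cdots u_{15}$. Since the $u_j$ normalize $P_F$ and $Q_F$, every element of $uP_FQ_FP_F$ is induced on $F$ by an element of $\Phi(U)$.

\smallskip
\emph{Step 2. Put $\varepsilon'=2^{-|F_0|-|Z|}$. If $h\in\G_F$ and $d_{F_0}(h,1)<\varepsilon'$, then $h\in P_FQ_FP_F$.}

Let $B=\{\omega:(h\omega)|_{F_0}\ne\omega|_{F_0}\}$, and let $C$ be any cylinder set obtained by fixing $\omega|_{F_0}$. The map $h$ sends $C\setminus B$ injectively into $C$. Hence there is $h_1\in P_F$ which agrees with $h$ outside $B$. Since $\mu(B\cap C)<\varepsilon'=\mu(E\cap C)$ for all $C$, there is $h_2\in P_F$ with $h_2(B)\subset E$. Then $h_2h_1^{-1}hh_2^{-1}\in Q_F$, which proves step 2.

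\smallskip
Let $g$ be a finitary element of the open set $\{g:d_{F_0}(g,u)<\varepsilon'\}$. Apply step 2 to $h=u^{-1}g$. We find that, for every sufficiently large $F$, the element $g$ is induced on $F$ by an element of $\Phi(U)$. Hence $\Phi(U)$ is dense in this open set, and lemma 1.5 applies.
\end{proof}

The corresponding statement for $R$ is easier.

\begin{proposition}
$\G=\Aut(R)$ is generated by $\G_{12}$, $\G_{23}$ and the inner automorphisms.
\end{proposition}

\begin{proof}
The inner automorphisms are dense. So it suffices to verify the hypothesis of lemma 1.5 for
\[
\Phi:\G_{12}\times\G_{23}\times\G_{12}\times\mathcal U(R)\to\G,\qquad \Phi(g_1,g_2,g_3,v)=g_1g_2g_3\Ad v .
\]
Let $U=U_1\times\dots\times U_4$ be a nonempty open box. Choose $v_0\in U_4$ and finitary $u_j\in U_j$ for $j\le3$, and put $u=u_1u_2u_3$. Choose a finite set $F_0$ such that $u_j\in\G_{F_0}$, and such that $U_j$ contains every element of the $j$-th factor that agrees with $u_j$ on $R_{F_0}$.

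An automorphism that almost fixes the matrix units of $R_{F_0}$ is implemented on $R_{F_0}$ by a unitary close to $1$ in $\|\cdot\|_2$. Hence every automorphism sufficiently close to $u\Ad v_0$ has the form $uh\Ad v$ with $v\in U_4$ and $h\in\G_{I\setminus F_0}$. Approximate $h$ by $h'\in\G_W$, where $W$ is finite and disjoint from $F_0$. Let $w\in\G_{12}$ exchange $W\cap I_1$ with a subset of $I_2\setminus(F_0\cup W)$. Then $wh'w\in\G_{23}$ and
\[
uh'\Ad v=(u_1w)(u_2\,wh'w)(u_3w)\Ad v\in\Phi(U).
\]
So $\Phi(U)$ is dense in a neighborhood of $u\Ad v_0$.
\end{proof}

The next lemma allows us to adjoin one element to a Kazhdan group.

\begin{lemma}
Let $p$ be a prime, and let $\Gamma$ be a group generated by a Kazhdan subgroup $L$ and an element $x$. Let $y\in L$, and let $C$ be the centralizer of $x$ in $L$. Assume that
\begin{enumerate}
\item[i)] $x^p=y^p=1$, and the commutator of $x$ and $y$ commutes with $x$ and $y$;
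\item[ii)] for every unitary representation $\cH$ of $L$ and every $\eta\in\cH^C$,
\[
\dist(\eta,\cH^L)\le\tfrac12\sqrt{p-1}\;\dist(\eta,\cH^y).
\]
\end{enumerate}
Then $\Gamma$ has property T.
\end{lemma}

\begin{proof}
Let $\cH$ be a unitary representation of $\Gamma$. Put $N=\langle x,y\rangle$, and let $P_x,P_y,P_N,P_L$ be the projections onto the respective invariant vectors. By i), $N$ is a quotient of the Heisenberg group over $\F_p$. In a nontrivial character of $N$ we have $P_xP_y=0$. In an irreducible representation of dimension $p$, the elements $x$ and $y$ act as the clock and shift matrices, so $\|P_xP_y\|=p^{-1/2}$. Hence $\|P_xP_y(1-P_N)\|\le p^{-1/2}$.

For $\xi\in\cH^L$ put $\delta(\xi)=\dist(\xi,\cH^x)$, $\eta=P_x\xi$ and $\xi'=\xi-P_N\xi$. Then $\eta=P_N\xi+P_x\xi'$ and $\|P_x\xi'\|^2\le\|\xi'\|^2/p$. Thus
\[
\delta(\xi)^2=\|\xi'\|^2-\|P_x\xi'\|^2\ge(p-1)\|P_x\xi'\|^2\ge(p-1)\dist(\eta,\cH^y)^2 .
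\]
The vector $\eta$ is $C$-invariant, because $C$ commutes with $x$. So ii) gives $\|\eta-P_L\eta\|\le\delta(\xi)/2$. The vector $\xi_1=P_L\eta\in\cH^L$ therefore satisfies
\[
\delta(\xi_1)\le\delta(\xi)/2,\qquad\|\xi_1-\xi\|\le\delta(\xi).
\]
Iterating, we obtain a Cauchy sequence. Its limit is $\Gamma$-invariant and lies within $2\delta(\xi)$ of $\xi$.

Now let $\zeta_n$ be almost $\Gamma$-invariant unit vectors. Since $L$ has property T, we have $\|P_L\zeta_n-\zeta_n\|\to0$. Since $x$ has finite order, $\delta(P_L\zeta_n)\to0$. Hence $\cH^\Gamma\ne0$.
\end{proof}

The group $L$ will consist of linear maps. Let $\mathcal M$ be the ring of $J\times J$ matrices over $\F_2$ with finitely many nonzero entries in each row and each column. The group $GL_3(\mathcal M)$ acts faithfully on $X=(\F_2^J)^3$ by continuous group automorphisms that preserve $\F_2^{(I)}$. So it acts on $R$ as well, and in both cases we regard it as a subgroup of $\G$. It contains the permutations of $I$. Note that $e_{kl}(a)\in\G_{I_k\cup I_l}$.

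\begin{lemma}
For every permutation $\pi$ of $I$ there is a set of at most $36$ elements of $\mathcal M$, closed under transposition, such that $\pi\in EL_3(A)$ for every unital subring $A\subset\mathcal M$ containing this set.
\end{lemma}

\begin{proof}
Call an involution of $I$ \emph{special} if, for some $k\neq l$, all its transpositions join a point of $I_k$ to a point of $I_l$. It is then described by a partial bijection of $J$. If $a$ is the matrix of this partial bijection, the involution equals $e_{kl}(a)e_{lk}(a^T)e_{kl}(a)$.

Let $\iota$ be an involution supported in a single $I_k$. Choose a set $S$ containing one point of each of its transpositions, and let $S'$ be the copy of $S$ in some other $I_l$. Let $\iota_1$ exchange $S$ with $S'$, and let $\iota_2$ exchange $S'$ with $\iota(S)$. Both are special, and $\iota=\iota_1\iota_2\iota_1$.

An arbitrary involution is a product of three special ones and three of the kind just considered. So it requires at most nine matrices and their transposes. Finally, every permutation is a product of two involutions.
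\end{proof}

We can now construct the Kazhdan group.

\begin{theorem}
There is a constant $n_0$ with the following property. Every countable subgroup $\Lambda$ of $\Aut(X,\mu)$, resp. of $\Out(R)$, is contained in a subgroup with Kazhdan's property T. This subgroup is generated by an abelian group of order at most $n_0$ and an element of order $3$.
\end{theorem}

\begin{proof}
Put $d=290$. By theorem 1.2 i), the group $EL_3(\F_2\langle z_1,\dots,z_d\rangle)$ over the free associative algebra has property T. Let $D$ be a constant as in \eqref{kaz} for the set of all elementary matrices. It is valid for $EL_3(A)$ whenever $A$ is a unital $\F_2$-algebra with $d$ generators. Fix a prime $p>3$ with $p-1\ge64D^2$.

By propositions 2.2 and 2.3 and theorem 1.4, there is a nonempty countable set $\Sigma\subset\G_{12}\cup\G_{23}$ of elements of order $p$ which generates a group containing $\Lambda$. In the case of $R$ this is meant modulo inner automorphisms. We construct a Kazhdan group $\Gamma\subset\G$ that contains $\Sigma$.

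\smallskip
\emph{The linear part.} Identify $J$ with $\F_p\times\F_p\times\mathbb N\times\mathbb Z\times\mathbb N$. Then
\[
I=\mathcal B\times\mathbb Z\times\mathbb N,\qquad\mathcal B=\F_p\times\F_p\times\mathbb N\times\{1,2,3\}.
\]
For $b\in\mathcal B$, denote its first, second and last coordinates by $t(b)$, $v(b)$ and $k(b)$. So $I_k$ is the part of $I$ where $k(b)=k$. A \emph{cell} is a set $\{(b,m)\}\times\mathbb N$, which we also denote by $(b,m)$. Permutations of $\mathcal B$, and of the set of cells, act on $I$ without changing the last coordinate. Fix $b_0$ with $t(b_0)=0$. We choose eight permutations of $I$.
\begin{itemize}
\item $y$ is the permutation of $\mathcal B$ that replaces $t(b)$ by $t(b)+v(b)$ and keeps the other coordinates.
\item For $k=1,2,3$, $c_k$ is a permutation of $\mathcal B$ that preserves $t$ and maps $\{b:k(b)\ne k\}$ onto $\{b:v(b)=-t(b)\}$. It exists because both sets are infinite and coinfinite in every level set of $t$.
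\item $s$ sends the cell $(b,m)$ to $(b,m+1)$.
\item Choose a permutation $\pi$ of $\mathcal B$ with $t\circ\pi^{-1}=t+1_{\{b_0\}}$. It exists because all level sets of both functions are infinite. Then $\pi_0$ sends $(b,0)$ to $(\pi b,0)$ and fixes the cells with $m\ne0$.
\item $\rho_1$ and $\rho_2$ map the cell $(b_0,0)$ onto $I_1\cup I_2$ and onto $I_2\cup I_3$, respectively.
\end{itemize}
Let $\tau$ be a transitive permutation of $J$. Let $A\subset\mathcal M$ be the unital ring generated by $\tau^{\pm1}$ and the matrices that lemma 2.5 provides for these eight permutations. It has at most $8\cdot36+2=d$ generators and is closed under transposition. The group $L=EL_3(A)$ has property T and contains the eight permutations.

\smallskip
\emph{The diagonal element.} Conjugating by $\rho_1^{-1}$ or $\rho_2^{-1}$ turns each element of $\Sigma$ into an element of order $p$ acting on the cell $(b_0,0)$. List the results as $(g_m)_{m\in\mathbb Z}$, with repetitions if necessary. Each $g_m$ can be transported to any other cell. For a function $\varphi:\mathcal B\to\F_p$, let $x_\varphi\in\G$ act as $g_m^{\varphi(b)}$ on the cell $(b,m)$, for all $b$ and $m$. We have
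\[
x_\varphi x_\psi=x_{\varphi+\psi},\qquad c\,x_\varphi\,c^{-1}=x_{\varphi\circ c^{-1}}
\]
for every permutation $c$ of $\mathcal B$. Put $x=x_t$ and $\Gamma=\langle L,x\rangle$.

The permutation $\pi_m=s^m\pi_0s^{-m}\in L$ applies $\pi$ to the cells with second coordinate $m$ and fixes all other cells. Hence $\pi_mx\pi_m^{-1}x^{-1}$ acts as $g_m$ on the cell $(b_0,m)$ and trivially elsewhere. Conjugating by $s^{-m}$, and then by $\rho_1$ or $\rho_2$, we see that $\Sigma\subset\Gamma$.

\smallskip
\emph{Property T.} We verify the hypotheses of lemma 2.4. Clearly $x^p=y^p=1$. Moreover $yxy^{-1}=x_{t-v}=x\,x_v^{-1}$, and $x_v$ commutes with $x$ and with $y$. This gives i).

Let $C$ be the centralizer of $x$ in $L$. It contains $c_1,c_2,c_3$, since they preserve $t$. Put $\theta_k=yc_k\in L$. This permutation maps $I\setminus I_k$ onto the part of $I$ where $t=0$, and there $x$ acts trivially. An elementary matrix $e$ lies in $\G_{I\setminus I_k}$ for some $k$, and therefore
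\begin{equation}\label{comm}
e'=\theta_k\,e\,\theta_k^{-1}\in C .
\end{equation}
Let $\eta$ be a $C$-invariant vector in a representation $\cH$ of $L$. Since $e=c_k^{-1}y^{-1}e'yc_k$, we get
\[
\|e\eta-\eta\|=\|e'y\eta-y\eta\|\le2\|y\eta-\eta\|\le4\dist(\eta,\cH^y).
\]
By \eqref{kaz} and the choice of $p$,
\[
\dist(\eta,\cH^L)\le4D\dist(\eta,\cH^y)\le\tfrac12\sqrt{p-1}\;\dist(\eta,\cH^y).
\]
This is ii). So $\Gamma$ has property T, and in the case of $R$ so does its image in $\Out(R)$.

\smallskip
\emph{Two finite groups.} Let $V\subset A$ be the $\F_2$-span of $1$ and the generators of $A$. Let $\sigma\in EL_3(\F_2)$ be the cyclic permutation of $I_1,I_2,I_3$. The relation $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$ shows that $\sigma$ and $e_{12}(V)$ generate $L$. Hence $\Gamma$ is generated by
\[
H=\theta_3\,e_{12}(V)\,\theta_3^{-1}\times\langle x\rangle\qquad\text{and}\qquad K=\theta_3\langle\sigma\rangle\theta_3^{-1}\cong\mathbb Z_3 .
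\]
By \eqref{comm}, $H$ is indeed a direct product. It is abelian, and its order divides $n_0=2^{d+1}p$.
\end{proof}

\begin{proof}[Proof of theorem 2.1]
By [FM], $\cR$ is the orbit relation of a countable group $\Lambda\subset\Aut(X,\mu)$. Let $\Gamma\supset\Lambda$ be the group just constructed, and let $\cS$ be its orbit relation. Then $\cR\subset\cS$. The element $s$ is a Bernoulli shift, so $\cS$ is ergodic and $L(\cS)$ is a II$_1$ factor. We show that this factor has property T, which implies property T for $\cS$.

The characters of $X$ form a group of unitaries $\hat X=M^3$, where $M=\F_2^{(J)}$, and they generate $L^\infty(X)$. An element $g\in L$ acts on $\hat X$ by $(g^{-1})^T$. The map $g\mapsto(g^{-1})^T$ is an automorphism of $L$, because $A$ is closed under transposition. The $A$-module $M$ is cyclic, because $\tau^{\pm1}\in A$. Therefore each of the subgroups $M\oplus M\oplus0$ and $0\oplus M\oplus M$ is the image of $A^2$ under a homomorphism $A^2\rtimes EL_2(A)\to\mathcal U(L(\cS))$.

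Let $\xi$ be a unit vector in an $L(\cS)$-bimodule, on which unitaries act by conjugation. Fix $\varepsilon<1/5$. We use theorem 1.2 ii) and property T of $\Gamma$. If $\xi$ is sufficiently central for a suitable finite set, independent of the bimodule, then it is moved by at most $\varepsilon$ by every element of these two subgroups and by every canonical unitary $u_\gamma$, $\gamma\in\Gamma$. It is then moved by at most $2\varepsilon$ by all of $\hat X$. So it lies within $2\varepsilon$ of an $\hat X$-invariant vector, and such a vector commutes with $L^\infty(X)$. It follows that $\xi$ is moved by at most $5\varepsilon<1$ by every unitary $au_\gamma$ with $a\in\mathcal U(L^\infty(X))$. These unitaries form a group that generates $L(\cS)$. The element of minimal norm in the closed convex hull of the orbit of $\xi$ under this group is a nonzero central vector.

It remains to compute the cost. Put $E_{kl}=\theta_3e_{kl}(A)\theta_3^{-1}$. These abelian groups have infinite orbits almost everywhere, since $A$ contains all powers of $\tau$. The groups
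\[
\langle x\rangle,\ E_{12},\ E_{13},\ E_{23},\ E_{21},\ E_{31},\ E_{32}
\]
generate $\Gamma$, and consecutive ones commute. So each consecutive pair generates an aperiodic hyperfinite relation, which has cost $1$. Successive relations of this chain have aperiodic intersection. The join of two relations of cost $1$ with aperiodic intersection has cost $1$ ([Gab], see also [KM, section 23]). Hence $\cS$ has cost $1$.
\end{proof}

\begin{remark}
Theorem 2.1 shows in particular that every countable p.m.p. equivalence relation on $X$ is contained in a finitely generated one, and in one of cost $1$. By theorem 2.6, $\cS$ is even generated by two finite subrelations whose classes have size at most $n_0$ and $3$. For the relations $\cR\times\Delta_Y$, the construction in [CDI] gives in addition a factor with trivial outer automorphism group and trivial fundamental group. We do not control these invariants.
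\end{remark}

We now return to the subfactors of [BP]. Those are obtained by choosing a Kazhdan group first and then letting it act on $R$. Here countably many automorphisms of $R$ can be prescribed in advance.

\begin{corollary}
Let $\Lambda\subset\Out(R)$ be countable. There are outer actions on $R$ of a finite abelian group $H_0$ and of $K=\mathbb Z_3$ such that the subgroup of $\Out(R)$ they generate contains $\Lambda$, and such that $R^{H_0}\subset R\rtimes K$ is an irreducible subfactor of index at most $3n_0$ whose standard invariant has property T.
\end{corollary}

\begin{proof}
We use the notation of the proof of theorem 2.6. The automorphisms $\sigma^{\pm1}$ and the nontrivial powers of $x$ move central sequences, so they are outer. If $a\in V$ has finitely many nonzero entries, then $e_{12}(a)$ is finitary and hence inner. Otherwise $a$ has infinitely many nonzero columns. The translations by the corresponding basis vectors of $\F_2^{(I_2)}$ then form a central sequence of unitaries in $R$, and $e_{12}(a)$ sends each of them to an orthogonal unitary. So $e_{12}(a)$ is outer.

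Let $V_0\subset V$ be a linear complement of the subspace of matrices with finitely many nonzero entries. Put $H_0=\theta_3e_{12}(V_0)\theta_3^{-1}\times\langle x\rangle$. The two factors have coprime orders and each acts outerly, so $H_0$ acts outerly. It has the same image in $\Out(R)$ as $H$. Its order is prime to $3$, so it meets $K$ trivially in $\Out(R)$. Now apply theorem 1.3.
\end{proof}

The following questions are left open.
\begin{enumerate}
\item[a)] Can the relation $\cS$ in theorem 2.1 be chosen so that $L(\cS)$ has trivial outer automorphism group and trivial fundamental group?
\item[b)] If a countable subgroup of $\Aut(X,\mu)$ acts essentially freely, is it contained in a Kazhdan subgroup that acts essentially freely?
\item[c)] Does corollary 2.8 hold with $H_0=\mathbb Z_2$, that is, at index $6$?
\end{enumerate}

\end{document}
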